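\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{lem}{Lemma}[section]
\newtheorem{tw}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{twA}{Theorem A}
\newtheorem*{twB}{Theorem B}
\newtheorem*{twC}{Theorem C}
\theoremstyle{definition}
\newtheorem{de}[lem]{Definition}
\newcommand{\rem}{\medskip\noindent{\bf Remark. }}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ov}{\overline}

\begin{document}

\title{Weak systolicity and the coarse geometry of hyperbolic spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a connected graph of bounded degree is Gromov hyperbolic if and only if it is quasi-isometric to a uniformly locally finite weakly systolic complex satisfying Osajda's local condition $SD_2^{\ast}(7)$. The complex can be taken to be the thickening of a CAT($-1$) cubical complex. Moreover, every hyperbolic group embeds quasi-isometrically in a hyperbolic right-angled Coxeter group. Boundaries of these Coxeter groups contain spheres of all dimensions, which disproves a conjecture of Januszkiewicz and \'Swi\k{a}tkowski.
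\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview}
Local combinatorial curvature conditions are easy to check, but few spaces may satisfy them. In \cite{Osa} Osajda introduced weakly systolic complexes and proved a Cartan--Hadamard theorem for them. He also showed that a local condition, $SD_2^{\ast}(7)$, makes the universal cover Gromov hyperbolic \cite[Theorem D]{Osa}. His main non-systolic examples \cite[Theorem C]{Osa} come from \emph{CAT($-1$) cubical complexes}, i.e.\ simply connected cubical complexes with flag-no-square links. These include the Davis complexes of hyperbolic right-angled Coxeter groups.

Such complexes were expected to be very special. Januszkiewicz and \'Swi\k{a}tkowski conjectured that the Gromov boundary of a CAT($-1$) cubical complex contains no sphere of dimension above $3$; see \cite[Section 6.4.3]{Osa} and \cite[Section 5]{Osa-c}. The same bound was asked about there for weakly systolic groups and for hyperbolic Coxeter groups.

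We show that there is no such restriction. Up to quasi-isometry, the local conditions of \cite{Osa} capture all hyperbolic graphs of bounded degree.

\subsection{Main results}
In Section~\ref{neg} we turn \cite[Theorem D]{Osa} into a characterization.

\begin{twA}[Theorem~\ref{converse} in the text]
For a connected graph $Z$ of bounded degree the following are equivalent.
\begin{enumerate}
\item $Z$ is Gromov hyperbolic.
\item $Z$ is quasi-isometric to a uniformly locally finite CAT($-1$) cubical complex.
\item $Z$ is quasi-isometric to a uniformly locally finite weakly systolic complex satisfying $SD_2^{\ast}(k)$ for all $k\geqslant 6$.
\item $Z$ is quasi-isometric to a simply connected $SD_2^{\ast}(7)$ complex.
\end{enumerate}
\end{twA}

Taking for $Z$ a net in $\mathbb H^5$ already disproves the conjecture. In Section~\ref{fold} we pass from complexes to groups.

\begin{twB}[Theorem~\ref{groups} in the text]
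For every $n$ there is a hyperbolic right-angled Coxeter group in which $\mathbb H^n$ embeds quasi-isometrically. Consequently, every hyperbolic group embeds quasi-isometrically in such a Coxeter group, and every finite-dimensional compact metrizable space embeds in the boundary of one.
\end{twB}

These Coxeter groups are weakly systolic, so both questions above are answered. Both theorems rest on the following fact, proved in Section~\ref{fill}.

\begin{twC}[Theorem~\ref{approx} in the text]
Every finite simplicial complex is a homotopy retract of a finite flag-no-square complex.
\end{twC}

\subsection{Motivations and earlier work}
The evidence for the conjecture came from triangulations. Complexes of dimension at most $3$ have flag-no-square triangulations \cite{PS}, but homology spheres of dimension at least $4$ do not \cite{JS}. Hyperbolic right-angled Coxeter groups of large dimension were built in \cite{JS,Osa-c}. Recent work controls their conformal dimension \cite{CDSS} and their fibring properties \cite{IMN}. To our knowledge, the largest sphere known in the boundary of such a group was still $S^3$, coming from the right-angled $120$--cell, and Theorem B was known for $n\leqslant 4$ only.

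Without the no-square condition the picture was understood. Hyperbolic groups embed quasi-isometrically in products of trees \cite{BDS} and are quasi-isometric to CAT(0) cubical complexes \cite{HW}. The Cartan--Hadamard theorem of \cite{Osa} has been extended to larger classes of complexes \cite{CCG,HL,GP}. Those results deduce global properties from local ones, while Theorem A goes the other way.

We borrow several ideas. The finite quotient of a Davis complex in Lemma~\ref{homology}, with its alternating sum over chambers, is the construction of \cite{Osa-c}, found independently by Haglund. We use it to kill homology rather than to create it. The face graph is also due to Haglund. Coding points by colored covers at all scales is in the spirit of \cite{BDS}. Theorem B uses an amalgamation theorem of Otto \cite{Ot1,Ot2}. Theorems A and C do not depend on it.

Our quasi-isometries are not equivariant. For cubical complexes this cannot be avoided, since there are infinite hyperbolic groups with property (T) \cite{NR}. We do not decide whether every hyperbolic group acts geometrically on a weakly systolic complex.

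\tableofcontents

\section{Preliminaries}

\subsection{Graphs}
Graphs are simplicial, and we identify a graph with its flag complex. Subgraphs are always full. An \emph{embedding} is an isomorphism onto a subgraph. A \emph{homomorphism} sends adjacent vertices to adjacent vertices. A \emph{square} is a full $4$--cycle, and a graph without squares is \emph{$5$--large} (or flag-no-square).

\begin{de}[Convexity]
A subgraph $D\subseteq X$ is \emph{convex} if, for every vertex outside $D$, its neighbors in $D$ form a clique (possibly empty).
\end{de}

This is the $3$--convexity of \cite[Definition 5.1]{Osa}. Cliques are convex, intersections of convex subgraphs are convex, and convexity is transitive. For cubical complexes the word keeps its usual meaning.

\begin{lem}[Attaching]\label{attach}
Let $X,Y$ be $5$--large graphs with a common subgraph $D$ that is convex in $Y$. Then $X\cup_D Y$ is $5$--large, and $X$ is convex in it.
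\end{lem}
\begin{proof}
Convexity is clear. A square lying in neither $X$ nor $Y$ has opposite vertices in $X\setminus D$ and $Y\setminus D$. The other two vertices lie in $D$ and contradict its convexity in $Y$.
\end{proof}

In this situation we say that $Y$ is \emph{attached} to $X$ along $D$.

\begin{de}[Stratification]
A graph $A$ is \emph{stratified} over a poset if its vertices are divided into \emph{strata} $A_p$ (possibly empty) such that:
\begin{itemize}
\item adjacent vertices lie in strata with comparable indices;
\item the neighbors in $A_{<p}$ of any vertex of $A_p$ form a clique.
\end{itemize}
Here $A_{<p}=\bigcup_{q<p}A_q$, and $A_{\leqslant p}$ is defined likewise. The neighbors in the second condition are called \emph{lower}.
\end{de}

\begin{lem}\label{strata}
The union of the strata over a downward closed set is convex. If every $A_{\leqslant p}$ is $5$--large, then so is $A$.
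\end{lem}
\begin{proof}
All neighbors of an outside vertex in such a union are lower. Given a square, choose a vertex $y\in A_p$ of it with $p$ maximal. The two neighbors of $y$ in the square lie in $A_{\leqslant p}$ and are not both lower. So one of them lies in $A_p$, and the fourth vertex is in $A_{\leqslant p}$ too.
\end{proof}

The \emph{face graph} $F(X)$ has the nonempty finite cliques of $X$ as vertices. Two of them are adjacent if their union is a clique. The singletons form a copy of $X$ in $F(X)$.

\begin{lem}[Face graph]\label{face}
If $X$ is $5$--large, so is $F(X)$. If $X$ is stratified, so is $F(X)$, a clique being placed in the highest stratum it meets. In particular, if $D$ is convex in $X$ then $F(D)$ is convex in $F(X)$.
\end{lem}
\begin{proof}
Given a square $(\alpha_1,\ldots,\alpha_4)$ in $F(X)$, choose distinct non-adjacent $x_1\in\alpha_1$, $x_3\in\alpha_3$, and likewise $x_2,x_4$. They form a square in $X$.

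The strata met by a clique form a chain, so adjacent cliques get comparable indices. If $y$ is a vertex of $\alpha$ in its highest stratum, every lower neighbor of $\alpha$ consists of lower neighbors of $y$. Hence any two of them are adjacent. For the last assertion use the two strata $D$ and $X\setminus D$.
\end{proof}

\subsection{Cubical complexes and Coxeter groups}
A flag complex satisfies $SD_2^{\ast}(k)$ if it has no $4$--wheels and, for $5\leqslant l<k$, each $l$--wheel with a pendant triangle lies in a ball of radius $1$. The \emph{thickening} of a cubical complex is the graph on its vertices in which two vertices are adjacent when they lie in a common cube. We need only the following facts about these notions.

\begin{tw}[{\cite[Corollary 7.8 and Theorem D]{Osa}}]\label{osa}
The thickening of a CAT($-1$) cubical complex is weakly systolic, hence $5$--large, and satisfies $SD_2^{\ast}(k)$ for all $k\geqslant6$. Simply connected $SD_2^{\ast}(7)$ complexes are Gromov hyperbolic.
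\end{tw}

The right-angled Coxeter group $W_X$ of a graph $X$ is generated by the vertices of $X$. They are involutions, and adjacent ones commute. The Davis complex $\Sigma_X$ is a simply connected cubical complex with vertex links $X$. Its $1$--skeleton is the Cayley graph of $W_X$, and its cubes are the cosets of the subgroups $W_\sigma$, for cliques $\sigma$. If $X$ is finite, then $W_X$ is residually finite, and it is hyperbolic when $X$ is $5$--large; see \cite{Dav}. A homomorphism of graphs induces a homomorphism of groups that does not increase word length.

\begin{lem}[Long words]\label{words}
Suppose that $r$ letters of a word in the generators of $W_X$ are marked. Assume that consecutive marked letters are distinct and non-adjacent. Assume also that no marked letter occurs a second time between its two marked neighbors, a missing neighbor being replaced by the end of the word. Then the word represents an element of length at least $r$.
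\end{lem}
\begin{proof}
By Tits' solution of the word problem, a shortest word is reached by repeatedly deleting two equal letters separated only by letters adjacent to them. No such deletion removes a marked letter, and the hypotheses persist.
\end{proof}

\section{Fillings}\label{fill}

The aim of this section is Theorem C. We kill loops and homology separately, and then apply the Hurewicz theorem.

For nonempty finite $5$--large graphs write $X\prec Y$ if, for some $m\geqslant0$, the iterated face graph $F^m(X)$ is a convex subgraph of $Y$. Then $X\subseteq F^m(X)\subseteq Y$. By Lemma~\ref{face} the relation $\prec$ is transitive, compatibly with these inclusions.

\begin{lem}[Killing loops]\label{loops}
For every $X$ there is $Y\succ X$ in which all loops of $X$ are null-homotopic.
\end{lem}
\begin{proof}
It suffices to fill the full cycles $(x_1,\ldots,x_l)$ with $l\geqslant5$. Form a disc by adding a cycle $(y_1,\ldots,y_l)$ with $y_i$ adjacent to $x_i$ and $x_{i+1}$, and a vertex $z$ adjacent to all $y_i$. The cycle $(x_i)$ is convex in this disc.

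The disc has no square through $z$, because the two common neighbors of $z$ and $x_i$ are adjacent. Now arrange the other vertices on a circle as $x_1,y_1,x_2,y_2,\ldots$, so that adjacent ones are at most two steps apart. As $2l>8$, a $4$--cycle does not wind around the circle. The two neighbors of its leftmost vertex are therefore adjacent. So the disc is $5$--large, and we attach one such disc along each cycle.
\end{proof}

\begin{lem}[Killing homology]\label{homology}
For every $X$ there is $Y\succ X$ such that the map $\wt H_\ast(X)\to\wt H_\ast(Y)$ is zero.
\end{lem}
\begin{proof}
Let $S$ be the set of nontrivial elements of the subgroups $W_\sigma\leqslant W_X$. The Cayley graph of $(W_X,S)$ is the thickening of $\Sigma_X$, so it is $5$--large. The neighbors of $1$ in it span $F(X)$.

Choose a finite quotient $G$ of $W_X$ in which every nontrivial product of at most four elements of $S$ survives, and on which the sign character $\varepsilon$ is defined. Closed paths of length at most $4$ in the Cayley graph of $(G,S)$ lift. Hence this graph is $5$--large, and the neighbors of $1$ still span $F(X)$. Let $Y$ be obtained by deleting the vertex $1$. Since there is no square through $1$, the subgraph $F(X)$ is convex in $Y$.

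Let $G_\sigma$ be the image of $W_\sigma$. Let $\mathcal C$ be the order complex of the cosets $gG_\sigma\neq\{1\}$, where $\sigma$ may be empty. For $g\in G$ define a simplicial map $j_g$ from the barycentric subdivision $X'$ to $\mathcal C$ by $j_g(\sigma)=gG_\sigma$. If $g\neq1$, then $j_g$ extends to a cone with apex $\{g\}$, so it is null-homotopic.

Given a simplex of $X'$, choose $s$ in its smallest clique. Then $j_g$ and $j_{gs}$ agree on that simplex, while $\varepsilon(gs)=-\varepsilon(g)$. Thus $\sum_g\varepsilon(g)j_g=0$ on chains, and $j_1$ is zero on reduced homology.

Finally, choose an element different from $1$ in every coset, taking for $G_\sigma$ a vertex of $\sigma$. Cosets are cliques, so this defines a simplicial map $\mathcal C\to Y$. Its composition with $j_1$ is a simplicial approximation $X'\to X$ of the identity, followed by the inclusion $X\subseteq Y$.
\end{proof}

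\begin{prop}[Filling]\label{filling}
For every $X$ there is $Y\succ X$ such that the inclusion $X\subseteq Y$ is null-homotopic.
\end{prop}
\begin{proof}
Apply the two lemmas alternately to get $X\prec X_1\prec X_2\prec\cdots$. The union is simply connected and acyclic, hence contractible. By compactness, $X$ is null-homotopic in some $X_i$.
\end{proof}

\begin{tw}[Stratified approximation]\label{approx}
Let $K$ be a finite complex of convex polytopes. There are a finite $5$--large graph $A$, stratified over the cells of $K$, and a continuous map $f\colon K\to A$ with $f(\phi)\subseteq A_{\leqslant\phi}$ for every cell $\phi$. Moreover, $f$ has a left homotopy inverse.
\end{tw}
\begin{proof}
We add the cells in order of dimension. Over a vertex of $K$ we put one vertex.

Suppose that $A$ and $f$ are defined over a subcomplex containing $\partial\phi$, and let $X=A_{<\phi}$. Proposition~\ref{filling} gives $Y$ containing some $F^m(X)$ convexly, with $X$ null-homotopic in $Y$. Replace $A$ by $F^m(A)$. By Lemma~\ref{face} this graph is $5$--large and stratified, and its part over $\partial\phi$ is $F^m(X)$. Attach $Y$ along this part, and let the new vertices form $A_\phi$. The map $f|_{\partial\phi}$ takes values in $X$, so it extends to a map $\phi\to Y$.

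Sending $A_\phi$ to the barycenter of $\phi$ defines a simplicial map $g$ from $A$ to the barycentric subdivision of $K$. We have $gf(\phi)\subseteq\phi$ for all $\phi$, so $gf$ is homotopic to the identity.
\end{proof}

\section{Walls}\label{walls}

In this section we repeat one approximation of a cube at all scales and assemble the copies into a $5$--large graph $\Gamma$. Fix $n\geqslant1$, let $I=[0,1]^n$, and use the maximum norm on $\mathbb R^n$. From now on ``bounded'' means bounded independently of the scale and of the position.

\subsection{Construction}
Apply Theorem~\ref{approx} to $I$, and let $M$ be the number of vertices of $A$. Reflecting in the facets of $I$, we obtain a graph $\wt A$ stratified over the cells of the unit grid, and a map $f\colon\mathbb R^n\to\wt A$. The graph $\wt A$ is $5$--large by Lemma~\ref{strata}, and its cliques have at most $M$ vertices.

For a vertex $b$ let $\pi(b)$ be the cell indexing its stratum. Let $C_b$ be the set of points $\xi$ such that the barycentric coordinate of $f(\xi)$ at $b$ is at least $1/M$. Discard the vertices with $C_b=\emptyset$. The sets $C_b$ are compact and cover $\mathbb R^n$.

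If $C_b$ meets $C_{b'}$, then $b,b'$ are equal or adjacent. If $C_b$ meets a cell $\phi$, then $\pi(b)\subseteq\phi$. By compactness and periodicity there is $\epsilon\in(0,1)$ such that both statements hold with ``meets'' replaced by ``is within distance $3\epsilon$ of''.

Fix an integer $N\geqslant6/\epsilon$ divisible by $4$. A \emph{block} is a cube of side $4/N$ with vertices in $\frac1N(4\mathbb Z+2)^n$. Let $U_b$ be the union of the blocks within distance $2/N$ of $C_b$. It lies in the $\epsilon$--neighborhood of $C_b$.

For $k\geqslant0$ rescale all of this by $h_k=N^{-k}$. The \emph{$k$--th grid} is the cubulation with vertex set $h_k\mathbb Z^n$. A \emph{cell of level $k$} is a cell of this grid contained in $I$. A \emph{wall of level $k$} is a vertex $b$ of the rescaled graph with $\pi(b)\subseteq I$. Cells of different levels are regarded as distinct, and so are walls. A wall of smaller level is called \emph{older}. The walls with $\pi(b)=\phi$ form the set $A_\phi$.

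Walls $b,b'$ of level $k$ have the following properties.
\begin{itemize}
\item[(W1)] If $\dist(U_b,U_{b'})\leqslant\epsilon h_k$, then $b,b'$ are equal or adjacent.
\item[(W2)] If $\phi$ is a cell of the $k$--th grid and $\dist(U_b,\phi)\leqslant\epsilon h_k$, then $\pi(b)\subseteq\phi$. Hence every point of $U_b$ is within distance $h_k$ of every point of $\pi(b)$.
\item[(W3)] $\partial U_b$ is a union of facets of blocks, lying in hyperplanes $x_i=t$ with $t\in h_{k+1}(4\mathbb Z+2)$. These belong to the $(k+1)$--st grid but not to the $k$--th, so each of them determines $k$.
\item[(W4)] The sets $C_b$ cover $I$, and $U_b$ contains the $2h_{k+1}$--neighborhood of $C_b$.
\end{itemize}

\begin{de}[Graph of walls]
The vertices of $\Gamma$ are the walls of all levels. Walls of the same level are adjacent as in $\wt A$. A wall $b$ is adjacent to an older wall $a$ if and only if $\pi(b)\subseteq\partial U_a$.
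\end{de}

For $T\subseteq I$ let $O_k(T)$ be the set of walls $a$ of level less than $k$ such that $\partial U_a$ meets $T$. For a cell $\phi$ of level $k$ put $O_\phi=O_k(\phi)$. Let $Q_\phi$ be the subgraph of $\Gamma$ on $O_\phi\cup A_{\leqslant\phi}$.

\begin{lem}[Old walls]\label{old}
\begin{enumerate}
\item Let $b$ have level $k$, and let $a\neq b$ have level at most $k$. If $\dist(\partial U_a,U_b)\leqslant\epsilon h_k$, then $a,b$ are adjacent.
\item If $\operatorname{diam}T\leqslant2h_k$, then $O_k(T)$ is a clique with at most $(n+1)M$ vertices.
\item Let $\psi\subseteq\phi$ be cells of levels $k+1$ and $k$. Then $O_\psi\subseteq Q_\phi$. If $\psi$ meets a face $\phi'$ of $\phi$, then $O_{\psi\cap\phi'}=O_\psi$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) For equal levels use (W1). Otherwise $\partial U_a$ is a union of cells of the $k$--th grid, and we use (W2).

(2) As $2h_k\leqslant\epsilon h_{k-1}$, the set is a clique by (1). At most $n$ hyperplanes of the $(k-1)$--st grid meet $T$. By (W3), at most $n$ levels below $k-1$ therefore occur in the clique. Each level contributes at most $M$ walls.

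(3) The first assertion follows from (W2). For the second, it suffices to intersect $\psi$ with one hyperplane $x_i=t$ of the $k$--th grid at a time. Let $\xi\in\psi\cap\partial U_a$, with $a$ of level at most $k$. Then $\xi$ lies in a facet $\beta\subseteq\partial U_a$ of a block, and $|\xi_i-t|\leqslant h_{k+1}$. By (W3), each endpoint of the $i$--th factor of $\beta$ equals $t$ or is at least $2h_{k+1}$ away from $t$. So that factor contains $t$. The projection of $\xi$ to the hyperplane thus lies in $\psi\cap\beta$.
\end{proof}

\begin{lem}[Local graphs]\label{local}
Each $Q_\phi$ is $5$--large and of bounded size. It is stratified over the faces of $\phi$, with $O_\phi$ as the stratum of the empty face. The graph $\Gamma$ is $5$--large and finite-dimensional.
\end{lem}
\begin{proof}
The older neighbors of $b\in A_{\leqslant\phi}$ lie in the clique $O_{\pi(b)}\subseteq O_\phi$. They are adjacent to every lower neighbor $b'$ of the same level, because $\pi(b')\subseteq\pi(b)$. So $Q_\phi$ is stratified.

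A square in $Q_\phi$ must contain some $a\in O_\phi$. The opposite vertex $b$ is not in $O_\phi$, and $\pi(b)\nsubseteq\partial U_a$. A common neighbor $b'\notin O_\phi$ of $a$ and $b$ satisfies $\pi(b')\subseteq\partial U_a$, hence $\pi(b')\subsetneq\pi(b)$. Thus the two remaining vertices are lower neighbors of $b$, a contradiction.

Order the cells by level and then by dimension. Then $\Gamma$ is built by attaching each $Q_\phi$ along $Q_\phi\setminus A_\phi$. Every clique of $\Gamma$ lies in some $Q_\phi$.
\end{proof}

\subsection{Colors}
Enumerate the walls in order of level. Say that $a$ is \emph{$\kappa$--close} to a wall $b$ of level $k$ if $a$ precedes $b$ and $\dist(\partial U_a,U_b)\leqslant\kappa h_k$. From now on \emph{close} means $4N$--close. By (W2), the neighbors of $b$ that precede it are close to it.

\begin{lem}[Coloring]\label{color}
There is a homomorphism $c$ from $\Gamma$ to a finite graph $\Xi$ with the following property. If $a$ is close to $b$, then $c(a)\neq c(b)$, and $c(a),c(b)$ are adjacent only if $a,b$ are.
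\end{lem}
\begin{proof}
For fixed $\kappa$, boundedly many walls are $\kappa$--close to $b$. Indeed, boundedly many hyperplanes of the $k$--th grid pass within distance $\kappa h_k$ of $U_b$. By (W3) this leaves boundedly many levels, and by (W2) boundedly many walls in each level.

Hence a greedy procedure gives a finite coloring $c_0$ in which $b$ differs from the walls $(8N+2)$--close to it, and from the walls close to a wall close to it. Of two walls close to $b$, the earlier is $(8N+2)$--close to the later. So they receive different colors.

Let $E(b)$ be the set of $c_0$--colors of the neighbors of $b$ that precede $b$. Put $c(b)=(c_0(b),E(b))$, and let $\Xi$ consist of the images of the vertices and edges of $\Gamma$.

Suppose that $a$ is close to $b$ and that $c(a),c(b)$ are adjacent. Then $c_0(b)\in E(a)$ or $c_0(a)\in E(b)$. The first case is excluded by the choice of $c_0$. In the second, $a$ has the color of a neighbor of $b$ that is close to $b$, so $a$ is that neighbor.
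\end{proof}

A \emph{colored graph} is a graph with a homomorphism to $\Xi$. Maps between colored graphs are required to preserve colors.

\section{Negative curvature}\label{neg}

Here we embed $\mathbb H^n$ in a Davis complex and deduce Theorem A.

\begin{prop}[Embedding]\label{embed}
Let $\lambda\colon\Gamma\to L$ be a homomorphism of colored graphs. Then $\mathbb H^n$ embeds quasi-isometrically in $W_L$ with its word metric.
\end{prop}
\begin{proof}
We let a wall $b$ stand for the generator $\lambda(b)$. For $\xi\in I$ let $w_k(\xi)$ be the product of the walls $b$ of level $k$ with $\xi\in U_b$. By (W1) these commute, and there are at most $M$ of them. Put
\[
\Phi(\xi,k)=w_0(\xi)w_1(\xi)\cdots w_k(\xi).
\]

Regard $(\xi,k)$ as the point $(\xi,h_k)$ of the upper half-space $\mathbb H^{n+1}$. These points are coarsely dense in $I\times(0,1]$. That region contains a hemisphere, which is an isometric copy of $\mathbb H^n$.

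Given $(\xi,k)$ and $(\xi',k')$, let $m$ be the largest integer with $m\leqslant\min(k,k')$ and $|\xi-\xi'|\leqslant2h_m$. The hyperbolic distance between the two points is $(k+k'-2m)\log N$ up to a bounded error. It therefore suffices to show that $g=\Phi(\xi,k)^{-1}\Phi(\xi',k')$ satisfies
\[
k+k'-2m\leqslant|g|\leqslant M(k+k'-2m+n+3).
\]

\medskip\noindent\emph{(Upper bound.)}
Let $T$ be the segment from $\xi$ to $\xi'$. If $a$ has level less than $m$ and $U_a$ contains exactly one of $\xi,\xi'$, then $a\in O_m(T)$. By Lemma~\ref{old}(1), such a wall commutes with all the letters following it in $w_0(\xi)\cdots w_{m-1}(\xi)$, or in the corresponding word for $\xi'$. Move these walls to the ends of the two words. What remains is the same for $\xi$ and $\xi'$. Hence
\begin{equation}\label{word}
g=w_k(\xi)\cdots w_m(\xi)\;u\;w_m(\xi')\cdots w_{k'}(\xi'),
\end{equation}
where $u$ is a product of distinct walls from $O_m(T)$. Now apply Lemma~\ref{old}(2).

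\medskip\noindent\emph{(Lower bound.)}
For $m<l\leqslant k$ mark in $w_l(\xi)$ a wall $b_l$ with $\xi\in C_{b_l}$. For $m<l\leqslant k'$ mark $b_l'$ in $w_l(\xi')$ in the same way.

By (W2) and (W4), the cell $\pi(b_{l+1})$ lies in the interior of $U_{b_l}$. So $b_l,b_{l+1}$ are non-adjacent, and likewise for $\xi'$. If both $b_{m+1}$ and $b'_{m+1}$ exist, then $|\xi-\xi'|>2h_{m+1}$. By (W2) these two walls are then distinct and non-adjacent, and neither occurs on the other side of $u$.

Let $a$ be any other letter of \eqref{word} between the marked neighbors of $b_l$, or one of these neighbors. Then $a\neq b_l$, and one of the following holds:
\begin{itemize}
\item $\xi\in U_a$, and $a$ has level $l-1$, $l$ or $l+1$;
\item $l=m+1$ and $a\in O_m(T)$;
\item $l=m+1$, $\xi'\in U_a$, and $a$ has level $m$ or $m+1$.
\end{itemize}
A wall $b$ of level $i$ has $\operatorname{diam}U_b\leqslant2h_i$, and $|\xi-\xi'|\leqslant2h_m$. So in each case one of $a,b_l$ is close to the other. The same holds for $b_l'$.

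By Lemma~\ref{color}, the image of the word \eqref{word} in $W_\Xi$ satisfies the hypotheses of Lemma~\ref{words}. Hence $|g|\geqslant k+k'-2m$.
\end{proof}

For uniformly locally finite $\Sigma$ the next lemma follows from \cite{Hag}. We need it without that assumption.

\begin{lem}[Convex hulls]\label{hull}
Let $\Sigma$ be a finite-dimensional CAT($-1$) cubical complex. If a connected graph $Z$ of bounded degree embeds quasi-isometrically in $\Sigma^{(1)}$, then $Z$ is quasi-isometric to a uniformly locally finite convex subcomplex of $\Sigma$.
\end{lem}
\begin{proof}
Let $\delta=\dim\Sigma$. We first note that at most $\delta$ hyperplanes cross two given disjoint hyperplanes $J,J'$. We may assume that no hyperplane separates $J$ from $J'$. Their carriers then meet in a convex subcomplex $C$, which is crossed by every hyperplane crossing both. At a vertex of $C$, the edges of $C$ are adjacent in the link to the two non-adjacent edges dual to $J$ and $J'$. So they are pairwise adjacent, and $C$ is a cube.

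The graph $\Sigma^{(1)}$ is hyperbolic by Theorem~\ref{osa}. Join the images of adjacent vertices of $Z$ by geodesics, and let $Y$ be the union of these paths. Any two vertices of $Y$ are joined in $Y$ by a uniform quasi-geodesic. The number of vertices of $Y$ in a ball is bounded in terms of its radius.

\medskip\noindent{\bf Claim.} For each $r$ there is $\nu(r)$ such that, for every $y\in Y$, at most $\nu(r)$ hyperplanes crossing $Y$ have carrier within distance $r$ of $y$.

\medskip\noindent{\bf Proof of Claim.}
Let $H$ be such a hyperplane, dual to an edge of $Y$ with endpoint $y'$. Carriers are convex. So the quasi-geodesic in $Y$ from $y$ to $y'$ stays within distance $r'$ of the carrier of $H$, where the integer $r'$ depends only on $r$. Put $R=(2r'+4)\delta$.

Only boundedly many $H$ have $\dist(y,y')\leqslant R$. For any other $H$, the quasi-geodesic contains a vertex $z$ with $\dist(y,z)=R$. By Dilworth's theorem, $2r'+4$ of the hyperplanes separating $y$ from $z$ are pairwise disjoint. The two middle ones separate the balls of radius $r'+1$ about $y$ and $z$, so they cross $H$. Thus each of the boundedly many vertices $z$ accounts for at most $\delta$ hyperplanes $H$. The Claim follows.

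\medskip
Let $r$ be a quasiconvexity constant of $Y$. Let $x$ be a vertex of the convex hull of $Y$, and let $y\in Y$ be nearest to $x$. If $H$ separates $x$ from $y$, some $y'\in Y$ lies on the side of $x$. So does the median of $x,y,y'$. This median is within distance $r$ of $Y$, and hence of $y$. Therefore $\dist(x,y)\leqslant\nu(r)$. By the Claim again, $x$ has degree at most $\nu(\nu(r))$ in the hull.
\end{proof}

\begin{tw}[Characterization of hyperbolicity]\label{converse}
Conditions (1)--(4) of Theorem A are equivalent.
\end{tw}
\begin{proof}
Assume (1). Bonk and Schramm \cite{BS} proved that a hyperbolic geodesic space with bounded growth at some scale, such as $Z$, embeds quasi-isometrically in some $\mathbb H^n$. By Proposition~\ref{embed} with $L=\Gamma$, the graph $Z$ embeds quasi-isometrically in $\Sigma_\Gamma^{(1)}$. By Lemma~\ref{local}, $\Sigma_\Gamma$ is a finite-dimensional CAT($-1$) cubical complex. Links in a convex subcomplex are full in the ambient links, so Lemma~\ref{hull} gives (2).

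The implications $(2)\Rightarrow(3)\Rightarrow(4)\Rightarrow(1)$ follow from Theorem~\ref{osa}, since weakly systolic complexes are simply connected.
\end{proof}

\rem For a net $Z$ in $\mathbb H^{n+1}$ we obtain a uniformly locally finite CAT($-1$) cubical complex whose Gromov boundary is $S^n$. Its links need not be spheres, so there is no conflict with \cite{JS}.

\section{Finite labellings}\label{fold}

To prove Theorem B we have to map $\Gamma$ to a \emph{finite} $5$--large colored graph. All graphs in this section are colored.

\subsection{Folding trees of graphs}
The following is the main theorem of \cite{Ot2}, on finite realisations of amalgamation patterns, stated for colored graphs and $4$--acyclicity. It rests on the groupoids constructed in \cite{Ot1}.

\begin{tw}[Otto]\label{otto}
Let $(B_s)$ be a finite family of nonempty finite graphs. Let $\mathcal R$ be a set of isomorphisms between their subgraphs, closed under inverses. There are a finite graph $L$ and a family of embeddings $B_s\to L$, called charts, with the following properties.
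\begin{enumerate}
\item[(a)] Each $B_s$ has a chart, and the charts cover all vertices and edges of $L$.
\item[(b)] If $\mu\colon B_s\to L$ is a chart and $\rho\in\mathcal R$ maps a subgraph of $B_t$ into $B_s$, then $\mu\rho$ extends to a chart $B_t\to L$.
\item[(c)] If the images of charts $\mu,\mu'$ meet, the partial map $\mu^{-1}\mu'$ is a composition, possibly empty, of members of $\mathcal R$.
\item[(d)] Join two vertices of $L$ whenever they lie in a common chart. The resulting graph has no squares, and each of its triangles lies in a chart.
\end{enumerate}
\end{tw}

\begin{lem}[Folding]\label{folding}
For every $m$ there is a finite $5$--large graph $L$ with the following property. Let a nonempty $5$--large graph $B_t$ with at most $m$ vertices be given for each node $t$ of a rooted tree. For each $t$ with parent $\ov t$, let $e_t$ be an isomorphism from a convex subgraph of $B_t$ to a convex subgraph of $B_{\ov t}$. Then there are embeddings $\mu_t\colon B_t\to L$ with convex images such that $\mu_t$ extends $\mu_{\ov t}e_t$.
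\end{lem}
\begin{proof}
Apply Theorem~\ref{otto} to all isomorphism types of such graphs, with $\mathcal R$ consisting of all isomorphisms between convex subgraphs. By (c), the intersection of two charts is convex in both.

Suppose that $y$ is adjacent to two non-adjacent vertices $x,z$ of a chart. By (d), the vertices $x,y,z$ lie in some chart, so $y$ lies in the intersection of the two charts. Thus charts are convex in $L$. By (d), two opposite vertices of any square of $L$ lie in a chart. The whole square would then lie in that chart, which is impossible. Finally, choose the $\mu_t$ from the root down, using (b).
\end{proof}

\subsection{Induction on dimension}
The \emph{parent} $\ov\psi$ of a cell $\psi$ of level $k+1$ is the smallest cell of level $k$ containing it, and $\psi$ is a \emph{child} of $\ov\psi$. We call $\psi$ \emph{inherited} if $\dim\psi=\dim\ov\psi$. All other cells, including those of level $0$, are \emph{fresh}.

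A cell of level $k+1$ is fresh exactly when it lies in a hyperplane of the $(k+1)$--st grid that is not in the $k$--th. Hence faces of fresh cells are fresh, and nonempty intersections of inherited faces of a cell are inherited. If $\phi'$ is an inherited face of $\phi$, then $\phi'=\phi\cap\ov{\phi'}$, and Lemma~\ref{old}(3) gives
\begin{equation}\label{same}
O_{\phi'}=O_\phi.
\end{equation}

\begin{prop}[Finite labelling]\label{label}
There is a homomorphism from $\Gamma$ to a finite $5$--large graph.
\end{prop}
\begin{proof}
By induction on $\dim\phi$ we construct:
\begin{itemize}
\item a set $\wh A_\phi\supseteq A_\phi$ of bounded size;
\item a graph $P_\phi$ on $O_\phi\cup\bigcup\wh A_{\phi'}$, where $\phi'$ runs over the faces of $\phi$, including $\phi$;
\item maps $\iota\colon\wh A_\psi\to P_\phi$ for the children $\psi$ of $\phi$.
\end{itemize}
They will satisfy the following conditions.
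\begin{itemize}
\item[(P1)] $P_\phi$ is $5$--large and stratified by the sets $\wh A_{\phi'}$, with $O_\phi$ at the bottom. It contains $Q_\phi$ and all $P_{\phi'}$ as subgraphs. Lower neighbors of vertices of $\wh A_{\phi'}$ lie in $P_{\phi'}$.
\item[(P2)] For a child $\psi$ of $\phi$, the maps $\iota$ on the strata of $P_\psi$, together with the inclusion $O_\psi\subseteq Q_\phi$, form a homomorphism $\iota\colon P_\psi\to P_\phi$.
\item[(P3)] If $\phi$ is inherited and $\dim\psi=\dim\phi$, this homomorphism is an isomorphism.
\item[(P4)] If $\phi$ is fresh, $\wh A_\phi$ is the disjoint union of $A_\phi$ and the sets $\wh A_\psi$ of its children, on which $\iota$ is the inclusion. Each edge of $P_\phi$ lies in $Q_\phi$, or in $P_\psi$ for a cell $\psi\subseteq\phi$ of the next level.
\end{itemize}

This suffices. Composing the maps $\iota$ along successive parents gives homomorphisms from every $P_\psi$ to the finite $5$--large graph $P_I$. They are compatible with passing to faces, and $\iota$ is the identity on $O_\psi$. So they send each wall to a single vertex. Every edge of $\Gamma$ lies in some $Q_\psi$, so we obtain a homomorphism $\Gamma\to P_I$.

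Assume that the construction has been done in dimensions less than $j$, where $j\geqslant0$.

\medskip\noindent\emph{(Step 1: the boundary of a cell.)}
Let $\phi$ be a cell of dimension $j$. Start with the clique $O_\phi$. Attach the graphs $P_{\phi'}$ of the proper faces in order of dimension, and finally $Q_\phi$, each along the complement of its top stratum. This is possible by (P1). We obtain a stratified $5$--large graph $B_\phi$ with top stratum $A_\phi$.

Let $\psi$ be a child of $\phi$ of dimension $j$. Let $D_\psi\subseteq B_\psi$ consist of $O_\psi$ and the strata $\wh A_\chi$ of the faces $\chi$ of $\psi$ lying in $\partial\phi$. By (P2) we already have a homomorphism $\iota\colon D_\psi\to B_\phi$.

\medskip\noindent{\bf Claim.} This homomorphism is an embedding with convex image.

\medskip\noindent{\bf Proof of Claim.}
If $\psi$ misses $\partial\phi$, then $D_\psi=O_\psi$ is a clique and we are done. Otherwise let $\mathcal S$ be the set of proper faces of $\phi$ that meet $\psi$. It is closed under intersections, because $\psi$ does not meet two opposite facets. For $\phi'\in\mathcal S$, the cell $\psi'=\psi\cap\phi'$ is a child of $\phi'$ of the same dimension. By Lemma~\ref{old}(3) we have $O_{\psi'}=O_\psi$.

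Let $E$ be the union of the $P_{\phi'}$ over the inherited $\phi'\in\mathcal S$, and let $E'$ be the union of the corresponding $P_{\psi'}$. If there are no such faces, put $E=E'=O_\psi$. By \eqref{same}, for inherited $\phi',\phi''\in\mathcal S$ we have
\[
P_{\phi'}\cap P_{\phi''}=P_{\phi'\cap\phi''},\qquad P_{\psi'}\cap P_{\psi''}=P_{\psi'\cap\psi''}.
\]
By (P1), every edge of either union lies in one of its members. So (P3) shows that $\iota\colon E'\to E$ is an isomorphism.

The rest of $D_\psi$ consists of the strata $\wh A_\chi$ for $\chi\in\mathcal X$. Here $\mathcal X$ is the set of faces of $\psi$ that lie in $\partial\phi$ but in no inherited member of $\mathcal S$. Their parents are fresh. By (P4), $\iota$ is the inclusion on these strata, and they miss $E$. Thus $\iota$ is injective, with image
\[
D=E\cup\bigcup_{\chi\in\mathcal X}\wh A_\chi .
\]

Using (P4), divide $B_\phi$ into the following \emph{pieces}. They are ordered as listed, and by dimension within each group:
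\begin{enumerate}
\item[(i)] $O_\phi$, followed by the sets $A_{\phi'}$ of the fresh proper faces $\phi'$;
\item[(ii)] the sets $\wh A_\chi$ of the children $\chi$ of fresh proper faces;
\item[(iii)] the sets $\wh A_{\phi'}$ of the inherited proper faces, followed by $A_\phi$.
\end{enumerate}
The neighbors of any vertex in earlier pieces form a clique. Indeed, in group (i) they are its lower neighbors in $Q_\phi$. In group (ii) they are its lower neighbors in $P_\chi$, by (P4). In group (iii) they are its lower neighbors in $B_\phi$, because a fresh cell has no inherited face.

In particular, for $\chi\in\mathcal X$, every edge from $\wh A_\chi$ to the same or an earlier piece comes from $P_\chi\subseteq D_\psi$. There are now two cases.

Suppose that $\mathcal S$ has an inherited member. Then $E$ is a union of pieces and contains all earlier neighbors of its vertices. Hence the same is true of $D$. So every edge in $D$ lies in $E$ or comes from some $P_\chi$ with $\chi\in\mathcal X$, and $\iota$ is an embedding. For a vertex outside $D$, all its neighbors in $D$ are earlier, so they form a clique.

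Suppose that all members of $\mathcal S$ are fresh. Then $E=O_\psi$ is a clique lying in group (i), by Lemma~\ref{old}(3). So $\iota$ is an embedding, as before. Let $y\notin D$. If $y$ has a neighbor in $D\setminus O_\psi$, that neighbor is earlier than $y$. Then $y$ comes after group (i), and all its neighbors in $D$ are earlier. Otherwise its neighbors in $D$ lie in $O_\psi$. Either way they form a clique. This proves the Claim.

\medskip\noindent\emph{(Step 2: subdividing a cell.)}
Form $B_\phi^+$ by adding to $B_\phi$ the top strata of the children $\chi$ of $\phi$. These are $\wh A_\chi$ if $\dim\chi<j$, and $A_\chi$ if $\dim\chi=j$. For a child $\psi$ of dimension $j$, let $e_\psi\colon B_\psi\to B_\phi^+$ be $\iota$ on $D_\psi$ and the inclusion elsewhere. These maps agree over common faces. The edges of $B_\phi^+$ are those of $B_\phi$ together with the images of the edges of all $B_\psi$.

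By the Claim and (P1), each $e_\psi$ is an embedding. Every child of $\phi$ is a face of a child of dimension $j$. So $B_\phi^+$ arises from $B_\phi$ by attaching, in order of dimension, the graphs $P_\chi$ (or $Q_\chi$ when $\dim\chi=j$). By Lemma~\ref{attach}, $B_\phi^+$ is $5$--large and $B_\phi$ is convex in it. Its size is bounded.

The image $e_\psi(B_\psi)$ is convex as well. For a vertex added over a child $\chi\nsubseteq\psi$, all its neighbors in the image are lower. For a vertex of $B_\phi$ outside the image, all its neighbors in the image lie in $\iota(D_\psi)$, and the Claim applies.

\medskip\noindent\emph{(Step 3: inherited cells.)}
The inherited cells of dimension $j$ form a forest under the parent relation, whose roots are the cells with a fresh parent. Apply Lemma~\ref{folding} to each tree, with the graphs $B_\phi^+$ and the maps $e_\phi$. We get one finite $5$--large graph $L$ and embeddings $\mu_\phi\colon B_\phi^+\to L$ with convex images.

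Let $P_\phi$ be a copy of $L$ in which $\mu_\phi(B_\phi)$ is identified with $B_\phi$. Let $\wh A_\phi$ consist of $A_\phi$ and all vertices outside $B_\phi$. Since $B_\phi\setminus A_\phi$ is convex in $P_\phi$, condition (P1) holds.

For a child $\chi$ of dimension less than $j$, let $\iota$ be $\mu_\phi$ on $\wh A_\chi$. For a child $\psi$ of dimension $j$, let $\iota\colon P_\psi\to P_\phi$ be the identity of $L$. This agrees with the maps already defined on $B_\psi\setminus A_\psi$, because $\mu_\psi=\mu_\phi e_\psi$ on $B_\psi$. So (P2) and (P3) hold.

\medskip\noindent\emph{(Step 4: fresh cells.)}
Let $\phi$ be fresh of dimension $j$. All its faces are fresh, so the maps $e_\psi$ are inclusions. Its children $\psi$ of dimension $j$ were treated in Step 3. Obtain $P_\phi$ from $B_\phi^+$ by attaching each $P_\psi$ along $B_\psi$, and define $\wh A_\phi$ and $\iota$ as in (P4). Then (P2) and (P4) hold by construction, and (P1) follows from Lemma~\ref{attach}.

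All sizes remain bounded, so the induction is complete.
\end{proof}

\begin{tw}[Embedding in Coxeter groups]\label{groups}
For every $n$ there is a finite $5$--large graph $L$ such that $\mathbb H^n$ embeds quasi-isometrically in the hyperbolic group $W_L$. Every connected hyperbolic graph of bounded degree is quasi-isometric to a convex subcomplex of some such $\Sigma_L$. Every finite-dimensional compact metrizable space embeds in some such $\partial W_L$.
\end{tw}
\begin{proof}
The first assertion follows from Propositions~\ref{label} and~\ref{embed}. The second then follows from \cite{BS} and Lemma~\ref{hull}. A quasi-isometric embedding $\mathbb H^n\to W_L$ induces a topological embedding $S^{n-1}\to\partial W_L$. Every finite-dimensional compact metrizable space embeds in a sphere, which gives the third.
\end{proof}

\rem The group $W_L$ acts geometrically on the thickening of $\Sigma_L$. Thus weakly systolic $SD_2^{\ast}(7)$ groups have spheres of all dimensions in their boundaries.

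\end{document}
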